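\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sing}{sing\,supp}

\begin{document}

\title[Chattering rays and Huygens' principle]{Chattering rays, Huygens'
principle and the wave trace of analytic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study first order symmetric systems with real analytic coefficients and
characteristics of variable multiplicity. We show that the generalized Huygens
principle fails for them: in every space dimension $n\geq2$ the singular support
of the fundamental solution can have interior points. We also construct an
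analytic elliptic system on a two-torus whose wave trace is singular at every
large time. The proofs use rays that change mode arbitrarily often near one
multiple characteristic, and a complex analytic argument that excludes
cancellations.
\end{abstract}

\maketitle

\section{Introduction}

Geometrical optics describes the singularities of solutions of a hyperbolic
equation in terms of rays. Consider a symmetric hyperbolic system
$\partial_t+iP$, where $P$ is a formally self-adjoint matrix of first order
differential operators in $n$ space variables, and let $E(t)=e^{-itP}\delta_0$
be its fundamental solution. If the eigenvalues of the principal symbol have
constant multiplicities, then $E(t)$ is smooth away from the endpoints of the
rays issued from the origin. This is the generalized Huygens principle of
Courant and Lax \cite{CL} (see also \cite{Lu}). In particular signals have sharp
fronts:
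\begin{equation}\label{eq:H}
\sing E(t)\ \text{ has measure zero.}
\end{equation}
The principle has a spectral counterpart when $P$ is elliptic on a closed
manifold. By the Poisson relation \cite{Ch,DG}, the wave trace $\tr e^{-itP}$ is
then singular only at zero and at periods of closed rays. Periods are critical
values of smooth functions of finitely many variables, so
\begin{equation}\label{eq:P}
\sing\tr e^{-itP}\ \text{ has measure zero.}
\end{equation}
For analytic coefficients this set is even discrete.

When multiplicities vary, a ray may pass from one eigenvalue to another wherever
two of them cross. For constant coefficients \eqref{eq:H} remains true, with no
assumption on multiplicities, by the work of Atiyah, Bott and G\aa rding
\cite{ABG}. For smooth coefficients one can insert infinitely many crossings on a
single ray by hand, as in \cite{IK}. Analytic coefficients do not allow this,
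and they form the natural class in which to ask whether \eqref{eq:H} and
\eqref{eq:P} survive. As far as we know, neither question has been decided. We
answer both in the negative.

\begin{thm}\label{thm:huygens}
For each $n\geq2$ there is a symmetric hyperbolic system $\partial_t+iP$ on
$\R\times\R^n$, with bounded, real analytic, time independent coefficients, such
that $\sing E(t)$ has non-empty interior in $\R^n$ for every $0<t<1$.
\end{thm}

\begin{thm}\label{thm:trace}
There are a self-adjoint elliptic first order system $P$ with real analytic
coefficients on a two-dimensional torus, and a number $T_0$, such that
\[
\sing\tr e^{-itP}\supset\{t\in\R:|t|\geq T_0\}.
\]
\end{thm}

Both theorems come from one family of operators. Let $D$ be the flat Dirac
operator, acting on $\C^2$-valued functions on the torus
\[
X=\R^2_{x,y}/\big(\Z(2\pi,2\delta)+\Z(0,2\pi)\big).
\]
In \eqref{eq:V} we define $405$ explicit real vector fields $V_j$ on $X$. Their
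coefficients are trigonometric polynomials of size $O(\kappa)$, where $\kappa>0$
is a parameter. Let $\B$ be the real Banach space of Hermitian $405\times405$
matrix functions on $X$ that extend to bounded holomorphic functions on
$\{|\mathrm{Im}\,x|,|\mathrm{Im}\,y|<1\}$, with the supremum norm on that
domain. Put
\begin{equation}\label{eq:PB}
P_j=D-i\big(V_j+\tfrac12\operatorname{div}V_j\big),\qquad
P_B=\bigoplus_jP_j+B\otimes1_{\C^2},
\end{equation}
and let $E_B(t,x,y)$ be the fundamental solution of $\partial_t+iP_B$ with pole
at the origin.

\begin{thm}\label{thm:main}
Let $\kappa>0$, and then $\delta>0$, be sufficiently small. There are $c,T_0>0$
such that, for all $B$ in a residual subset of $\B$,
\begin{align}
\sing E_B&\supset\Omega:=\{0<x<1,\ 0<y<cx,\ |t-x|<y^2/10\},\label{eq:Omega}\\
\sing\tr e^{-itP_B}&\supset\{|t|\geq T_0\}.\label{eq:halfline}
\end{align}
\end{thm}

The examples can thus be taken arbitrarily close to a direct sum of Dirac
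operators. We have not tried to minimize their rank. Their principal symbol has
a crossing of high multiplicity, and we make no claim about generic principal
symbols.

For a fixed sequence of modes, the travel times between two points are critical
values of a function of finitely many variables. A counterexample therefore
needs rays with unboundedly many corners in bounded time. We produce them near
one covector at which all positive eigenvalues meet. There a ray can make a loop
through two auxiliary modes and return to its original mode. On a transversal
plane each loop expands the radius and contracts the angle. The images of the
loops overlap and cover all angles, so that the loops can be undone
indefinitely, starting from any point. This makes the fronts dense in an open
set. It remains to show that infinitely many overlapping fronts do not cancel.
For this we use the holomorphic dependence on $B$ to isolate one ray in one term
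of the Dyson series.

The literature on multiple characteristics is extensive. Special geometries of
the crossing are treated in \cite{LG,MU,BD}, and general upper bounds for the
wave front set are found in \cite{KT,Iv}. Closest to our setting are the papers
of Rozenblum \cite{Ro} and of Kamotski and Ruzhansky \cite{KR} on systems with
smoothly diagonalizable principal symbol. They show that the terms of the Dyson
series become arbitrarily smooth when the crossings are transversal,
respectively of finite order. This reduces the singularities of any fixed
strength to finitely many terms, but it does not control the closure of the
union of all the fronts.

The accumulation of corners that we use is known in optimal control as
chattering, or Fuller's phenomenon \cite{Fu,Ku}. Zelikin, Lokutsievskii and
Hildebrand \cite{ZLH} found fractal families of chattering trajectories in
piecewise smooth Hamiltonian systems. Our covering argument is of the kind used
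for blenders \cite{BoD}. Holomorphic dependence on a potential was used to prove
generic lower bounds by Christiansen \cite{Chr}. A related failure of Sard's
theorem, for the endpoint map of a smooth non-analytic distribution, was
recently found by Lerario, Rizzi and Tiberio \cite{LRT}.

Section \ref{sec:prelim} defines the operators and the rays, and recalls what we
need about Fourier integral operators. Section \ref{sec:red} reduces Theorem
\ref{thm:main} to a geometric lemma and an analytic one. The loops are computed
in Section \ref{sec:loops} and iterated in Section \ref{sec:density}, which
leads to the geometric lemma in Section \ref{sec:rays}. The analytic lemma is
proved in Section \ref{sec:cancel}, with the help of an estimate from Appendix
\ref{sec:app}. Section \ref{sec:end} deduces Theorems \ref{thm:huygens} and
\ref{thm:trace}.

\section{Preliminaries}\label{sec:prelim}

\subsection{The operators}

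We write $z=(x,y)$ for points, $\zeta=(\xi,\eta)$ for covectors, and
$w=(y,\eta)$. Let $\varepsilon=2\pi/101$, and for $k\in\Z/101\Z$ let $R_k$ be
the rotation of the $w$-plane by the angle $k\varepsilon$. The indices $j$,
which we call \emph{modes}, are the $405$ symbols $0,k',k'',\bar k',\bar k''$.
To each mode we attach a linear function of $(r,w)\in\R\times\R^2$. Starting
from
\[
h'(r,w)=4(r-y-\eta),\qquad h''(r,w)=3\eta-4r,
\]
we set $h_0=0$ and
\begin{gather*}
h_{k'}(r,w)=h'(r,R_k^{-1}w),\qquad h_{k''}(r,w)=h''(r,R_k^{-1}w),\\
h_{\bar\jmath}(r,y,\eta)=h_j(-r,-y,\eta).
\end{gather*}
Write $h_j=a_j\eta+b_jy+c_jr$. For the modes $0,k',k''$ the vector $(a_j,-b_j)$
equals $0$, $R_k(-4,4)$, $R_k(3,0)$ respectively. Since $\tan k\varepsilon$ is
irrational for $k\neq0$, and $a_{\bar\jmath}=a_j$, we see that
\begin{equation}\label{eq:distinct}
a_0,\quad a_{k'}=a_{\bar k'},\quad a_{k''}=a_{\bar k''}\quad
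\text{are three distinct numbers, for each }k.
\end{equation}
The functions $f=\sin x$ and $g=\sin(y-\delta x/\pi)+(\delta/\pi)\sin x$ are
defined on $X$. They are odd, and they agree with $x$ and $y$ up to $O(|z|^3)$.
The vector fields in \eqref{eq:PB} are
\begin{equation}\label{eq:V}
V_j=\kappa a_j\,\partial_y+(\kappa b_j\,g+\kappa^2c_j\,f)\,\partial_x .
\end{equation}
We take $0\leq\delta\leq1$, and $\kappa$ so small that $|V_j|<1/10$. The
principal symbol of $P_j$ has the two eigenvalues
$\pm|\zeta|+\langle V_j,\zeta\rangle$, so $P_B$ is elliptic. We put
\[
p_j=|\zeta|+\langle V_j,\zeta\rangle,\qquad\Sigma_j=\{p_j=1\}\subset T^*X .
\]
The eigenline belonging to $p_j$ does not depend on $j$. We denote by
$\nu(\zeta)\in\C^2$ a unit vector spanning it. All the $\Sigma_j$ contain the
two points $m_\pm=(0,0;\pm1,0)$.

\begin{lem}\label{lem:drift}
For each small $\kappa>0$ there are $\delta_0,c_0>0$ and neighborhoods
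$\mathcal U_\pm$ of $m_\pm$ in $T^*\R^2$ with the following property. If
$0\leq\delta\leq\delta_0$, every Hamiltonian trajectory of $p_j$ starting in
$\mathcal U_\pm$ satisfies
\[
|\dot x\mp1|<\tfrac1{10},\quad|\xi\mp1|<\tfrac1{10},\quad|y|<1
\qquad\text{for }0\leq t\leq3\pi .
\]
If $j\neq0$ it also satisfies $|y|+|\eta|\geq c_0$ for $1\leq t\leq3\pi$.
\end{lem}

\begin{proof}
For $\delta=0$ the trajectory starting at $m_\pm$ has
$\dot x,\xi=\pm1+O(\kappa)$ and
\[
\eta=\mp\kappa b_jt+O(\kappa^2),\qquad
y=\kappa\big(a_jt\mp\tfrac12b_jt^2\big)+O(\kappa^2).
\]
Here $(a_j,b_j)\neq0$ for $j\ne0$. Fix $\kappa$ small and use continuity in
$\delta$ and in the initial point.
\end{proof}

From now on $\kappa$ is fixed. Constants may depend on $\kappa$. In Sections
\ref{sec:loops} and \ref{sec:density} they are uniform in
$\delta\in[0,\delta_0]$.

\subsection{Broken rays}

An \emph{arc of mode $j$} is a Hamiltonian trajectory of $p_j$ in $\Sigma_j$, of
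finite positive duration. By Euler's identity its duration equals
$\int\xi\,dx+\eta\,dy$. Arcs of mode $0$ project to straight segments. A
\emph{ray} is a continuous curve in $T^*X$ made of finitely many arcs, with
consecutive arcs of different modes. The junctions are its \emph{corners}. The
\emph{label} of a corner consists of its base point in $X$, its incoming mode
and its outgoing mode. An \emph{open ray} starts over $0$, ends over some point
$z_*$, and has first and last arcs of mode $0$. A \emph{closed ray} is a
periodic one, started at one of its corners. It may be an iterate.

Where $\{p_i,p_j\}\neq0$, the set $C_{ij}=\Sigma_i\cap\Sigma_j$ is a surface
transversal to the flows in both $\Sigma_i$ and $\Sigma_j$. Sliding along
trajectories defines local diffeomorphisms between such transversals. We call
these maps, and their compositions, holonomies.

\begin{defn}\label{def:reg}
An open or closed ray with at least one corner is \emph{regular} if it has the
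following three properties.
\begin{enumerate}
\item At each corner the two modes satisfy $\{p_i,p_j\}\ne0$. The ends of each
arc are not conjugate. Corners with the same base point have the same label. If
the ray is open, no corner lies over $0$ or $z_*$.
\item If the ray is closed, $1$ is not an eigenvalue of its linearized holonomy.
If it is open, the linearized holonomy does not map the tangent line of
$\Sigma_0\cap T_0^*X$ to that of $\Sigma_0\cap T_{z_*}^*X$, modulo the flow
direction.
\item No other ray of the same kind has the same duration, the same list of
labels up to order, and the same endpoint $z_*$ (if open) or the same initial
label (if closed).
\end{enumerate}
\end{defn}

If the ends of an arc are not conjugate, then points $z,z'$ close to their
projections are joined by a unique nearby arc. Its duration $d(z',z)$ is smooth,
and $-\partial_zd$, $\partial_{z'}d$ are its initial and final covectors. For a
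regular ray with $N$ corners, let $\mathcal T$ be the sum of these functions over
all arcs. It is a function of the $N$ base points of the corners, the ends of an
open ray being held fixed.

\begin{lem}\label{lem:hess}
A regular ray gives a non-degenerate critical point of $\mathcal T$.
\end{lem}

\begin{proof}
The derivative of $\mathcal T$ at a corner is the incoming covector minus the
outgoing one, so the point is critical. A null vector of the Hessian gives
variations of the arcs, each within its $\Sigma_j$, that agree in $T^*X$ at the
corners. At each corner we obtain a vector tangent to $C_{ij}$, and consecutive
vectors are related by the linearized holonomy. For an open ray the variations
at the two ends are tangent to the fibers. By property (2) all these vectors
vanish.
\end{proof}

\subsection{Fourier integral operators}\label{sub:fio}

Let $e_j(s,z',z)$ be the kernel of $e^{-isP_j}$. The principal symbol of $P_j$
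has simple eigenvalues, so the following standard facts apply
(\cite[Chs.~VIII, IX]{Ta}, \cite[Ch.~25 and \S29.1]{Ho}).

(F1) The kernel vanishes when $\operatorname{dist}(z',z)>2|s|$. Locally it is a
smooth function plus a finite sum of oscillatory integrals
$\int e^{i\varphi(s,z',z,\omega)}a\,d\omega$ with classical amplitudes. Each
$\varphi$ is a non-degenerate homogeneous phase that parametrizes a piece of the
graph of the flow of $\pm|\zeta|+\langle V_j,\zeta\rangle$. On the support of
$a$, the quantity $\mp\partial_s\varphi$ is positive and comparable to
$|\omega|$.

(F2) Microlocally near an arc with non-conjugate ends one may take
$\varphi=\omega(d(z',z)-s)$ with $\omega>0$. The amplitude then has order $1/2$.
Its principal part on the arc is a non-zero multiple of
$\nu(\zeta')\nu(\zeta)^*$, where $\zeta,\zeta'$ are the initial and final
covectors.

\section{First reductions}\label{sec:red}

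We split Theorem \ref{thm:main} into a statement about rays and a statement
about cancellation.

\begin{lem}\label{lem:rays}
Let $c,\delta>0$ be sufficiently small.
\begin{enumerate}
\item[(i)] For each $(t_*,z_*)\in\Omega$ there are regular open rays ending over
$z_*$ whose durations converge to $t_*$.
\item[(ii)] There is a non-empty open interval $J\subset(0,\infty)$ each point
of which is a limit of durations of closed rays all of whose iterates are
regular.
\end{enumerate}
\end{lem}

\begin{lem}\label{lem:cancel}
Fix a regular ray of duration $T$. For all $B$ outside a meagre subset of $\B$,
we have $(T,z_*)\in\sing E_B$ if the ray is open and ends over $z_*$, and
$T\in\sing\tr e^{-itP_B}$ if it is closed.
\end{lem}

To deduce Theorem \ref{thm:main}, choose countably many of the open rays whose
points $(T,z_*)$ have closure containing $\Omega$. Choose also countably many of
the closed rays whose durations have closure containing $J$. Apply Lemma
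\ref{lem:cancel} to all these rays and to the iterates of the closed ones.
Singular supports are closed, so for a residual set of $B$ we obtain
\eqref{eq:Omega}, and the trace is singular on $\bigcup_{q\geq1}qJ$. This union
contains a half-line. The trace at $-t$ is the complex conjugate of the trace at
$t$, and \eqref{eq:halfline} follows.

\section{The loop maps}\label{sec:loops}

We now work near $m_+$. The surface $S=\Sigma_0\cap\{x=0\}$ is a transversal
with coordinates $w=(y,\eta)$. The trajectory of mode $0$ through $w\in S$
projects to the line
\begin{equation}\label{eq:line}
x\longmapsto\big(x,\ y+x\,\eta(1-\eta^2)^{-1/2}\big).
\end{equation}
We call $w$ the \emph{datum} of this line. The $k$th \emph{loop map} $\Phi_k$ is
the holonomy
\[
S\longrightarrow C_{0k'}\longrightarrow C_{k'k''}\longrightarrow C_{k''0}
\longrightarrow S
\]
along the modes $0,k',k'',0$. For the moment we allow flow times of either sign.

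\begin{lem}\label{lem:loop}
The three crossings above are transversal at $m_+$. The map $\Phi_k$ is a local
diffeomorphism fixing $0$, and
\[
D\Phi_k(0)=R_kAR_k^{-1},\qquad A=\begin{pmatrix}0&-1/4\\4&2\end{pmatrix}.
\]
The three corners occur at $\kappa x=r_i(R_k^{-1}w)+O(|w|^2)$, where
\[
r_1=y+\eta,\qquad r_2=r_1+(y+\eta/4),\qquad r_3=r_2+(y+\eta/4).
\]
\end{lem}

\begin{proof}
Up to terms of second order at $m_+$ we have
$p_j-1=\xi-1+\kappa h_j(\kappa x,w)$. In the linearized problem, with
$r=\kappa x$ as time, the point $w$ moves in mode $j$ with velocity
$(a_j,-b_j)$. Two modes cross where $h_i=h_j$. By rotational symmetry we may
take $k=0$.

In mode $0$ the point is at rest, and $h'$ vanishes at $r=r_1$. After a further
time $\tau$ in mode $k'$ the point is $(y-4\tau,\eta+4\tau)$, and
\[
h'=4\tau,\qquad h''=8\tau-4y-\eta .
\]
These agree at $\tau=y+\eta/4$. In mode $k''$ the velocity is $(3,0)$, and $h''$
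decreases from the value $4\tau$ at rate $4$. It vanishes after the same time
$\tau$, at the point $(y-\tau,\eta+4\tau)=Aw$. In each crossing the difference
of the two Hamiltonians has non-zero derivative along the flow, which is
transversality. The implicit function theorem completes the proof.
\end{proof}

Let $(\rho,\theta)$ be polar coordinates in the $w$-plane. The \emph{slope} of a
non-zero tangent vector is $|d\rho|/(\rho|d\theta|)\in[0,\infty]$. The matrix
$A$ has determinant one. It maps the quadrant $0\leq\theta\leq\pi/2$ onto the
sector $\pi/2\leq\theta\leq\pi/2+\beta$, where $\beta=\arctan\frac18$. We shall
use the inequalities
\begin{equation}\label{eq:numbers}
\beta-\varepsilon>0.06,\qquad\beta+\varepsilon<0.19,\qquad51\beta>2\pi .
\end{equation}
Given small constants $\varepsilon_0,\rho_0>0$, we call a step
$w\mapsto\Phi_k(w)$ \emph{admissible} if
\[
0<|w|<\rho_0,\qquad
-\varepsilon_0<\theta(w)-k\varepsilon<\pi/2+\varepsilon_0\pmod{2\pi}.
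\]

\begin{lem}\label{lem:adm}
If $\varepsilon_0$, and then $\rho_0$, are small enough, every admissible step
$w\mapsto w'=\Phi_k(w)$ has the following properties.
\begin{enumerate}
\item[(a)] One has $|w'|>2|w|$, and the three corners satisfy
\[
0.9|w|<\kappa x_1<\kappa x_2<\kappa x_3<0.8|w'| .
\]
\item[(b)] A vector of slope $\leq3$ at $w'$ is the image of a vector of slope
$\leq3$ on which $|d\theta|$ is at least four times as large.
\item[(c)] A vector of slope $\geq7$ at $w$ is mapped to a vector of slope
$\geq7$ on which $|d\rho|$ is at least $1.3$ times as large.
\item[(d)] If $\theta(w)-k\varepsilon\in(\pi/2-\varepsilon,\pi/2]$, a vector of
slope $0$ at $w$ is mapped to a vector of slope $\geq7$.
\end{enumerate}
\end{lem}

\begin{proof}
By continuity and homogeneity it suffices to prove the strict inequalities for
$A$, at a unit vector $e=(\cos\phi,\sin\phi)$ with $0\leq\phi\leq\pi/2$. With
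$e^\perp=(-\sin\phi,\cos\phi)$ we have
\begin{align*}
Ae&=\big(-\tfrac14\sin\phi,\ 4\cos\phi+2\sin\phi\big),\\
Ae^\perp&=\big(-\tfrac14\cos\phi,\ 2\cos\phi-4\sin\phi\big).
\end{align*}
Hence $|Ae|>2$ and $|Ae^\perp|<4.1$, so that
$|Ae\cdot Ae^\perp|<2.1\,|Ae|^2$. Moreover
$1\leq r_1<r_2<r_3=\frac34(4\cos\phi+2\sin\phi)\leq\frac34|Ae|$. This gives (a).

The vector $\mu e+e^\perp$ at $e$ has $d\rho=\mu$ and $d\theta=1$. Its image has
$d\theta=|Ae|^{-2}$ and $d\rho=\mu'/|Ae|$, and so has slope $|\mu'|$, where
\[
\mu'=|Ae|^2\mu+Ae\cdot Ae^\perp .
\]
If $|\mu'|\leq3$ then $|\mu|<3/4+2.1<3$, which gives (b). If $|\mu|\geq7$ then
$|\mu'|>0.7|Ae|^2|\mu|$, which gives (c); radial vectors stay radial and are
more than doubled. In case (d) we have $4\cos\phi+2\sin\phi\geq2$ and
$2\cos\phi-4\sin\phi<-3.8$, so $Ae\cdot Ae^\perp<-7.5$.
\end{proof}

Next we record the action of a loop. Let $\mathcal A_k(w)$ be the integral of
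$\xi\,dx+\eta\,dy$ along the path from $S$ back to $S$ that defines $\Phi_k(w)$.
Each piece of this path is a characteristic of some $\Sigma_j$. By Stokes'
theorem, $d\mathcal A_k=\Phi_k^*(\eta\,dy)-\eta\,dy$. Put
\[
\alpha=\tfrac12(y\,d\eta-\eta\,dy)=\tfrac12\rho^2d\theta,\qquad
\sigma_k=\mathcal A_k-\tfrac12\Phi_k^*(y\eta)+\tfrac12y\eta .
\]
Linear maps of determinant one preserve $\alpha$, and $\sigma_k(0)=0$. Therefore
\begin{equation}\label{eq:sigma}
d\sigma_k=\alpha-\Phi_k^*\alpha,\qquad\sigma_k(w)=O(|w|^3).
\end{equation}

\section{Density of travel times}\label{sec:density}

A \emph{chain} is a sequence $w_0,\dots,w_n$ of admissible steps
$w_i=\Phi_{k_i}(w_{i-1})$, with $w_0$ on the positive $\eta$-axis. A
\emph{target of value $t_*$} is a smooth curve
\[
\gamma=\{\rho=\rho(\theta):|\theta-\theta_c|\leq0.03\}\subset\{0<\rho<\rho_0\}
\]
of slope $\leq3$, together with the function $u$ on $\gamma$ determined by
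$du=\alpha$ and $u(\theta_c)=t_*$.

\begin{prop}\label{prop:chains}
Let $\rho_0$ be small enough. For each target $(\gamma,u)$ of value $t_*$ there
is a sequence of chains, with $n\to\infty$ and $w_n\in\gamma$, such that
\begin{equation}\label{eq:converge}
u(w_n)+\sum_{i=1}^n\sigma_{k_i}(w_{i-1})\longrightarrow t_* .
\end{equation}
The images of $\partial_y$ and $\partial_\eta$ under
$D(\Phi_{k_n}\circ\dots\circ\Phi_{k_1})(w_0)$ have slope $\geq7$, and their
lengths tend to infinity.
\end{prop}

\begin{proof}
We first pull the target back. By \eqref{eq:numbers}, its angles lie in one of
the intervals $k\varepsilon+[\pi/2,\pi/2+\beta]$. The angles of
$\gamma^-=\Phi_k^{-1}(\gamma)$ are then within $O(\rho_0)$ of
$k\varepsilon+[0,\pi/2]$, so all steps from $\gamma^-$ to $\gamma$ are
admissible. By Lemma \ref{lem:adm}, $\gamma^-$ is a graph over $\theta$ of slope
$\leq3$, with radii less than half those of $\gamma$. It extends by an angle of
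at least $0.12$ on each side of the preimage $w_c$ of the center of $\gamma$.
The bound on the slope shows that $\rho$ is comparable to $|w_c|$ on $\gamma^-$.

Put $u^-=u\circ\Phi_k+\sigma_k$ on $\gamma^-$. By \eqref{eq:sigma},
\[
du^-=\tfrac12\rho^2d\theta,\qquad u^-(w_c)=t_*+O(|w_c|^3).
\]
Thus $u^-=t_*+O(|w_c|^2)$ on all of $\gamma^-$, and $u^-$ takes the value $t_*$
at an angle within $O(|w_c|)$ of that of $w_c$. For small $\rho_0$, the curve
$\gamma^-$ therefore contains a new target of value $t_*$, with function $u^-$.

We repeat this construction. For every $l\geq1$ we obtain a curve $\gamma_l$ in
$\{\rho<2^{-l}\rho_0\}$ that is a graph over an interval of angles of length at
least $0.24$. Each of its points is carried into $\gamma$ by $l$ admissible
steps. For these steps the sum in \eqref{eq:converge} equals $t_*+O(4^{-l})$.

It remains to reach $\gamma_l$ from the $\eta$-axis. Put $\vartheta_0=\pi/2$.
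Given $\vartheta_{i-1}$, choose $k_i$ with
$\vartheta_{i-1}-k_i\varepsilon\in(\pi/2-\varepsilon,\pi/2]$, and let
$\vartheta_i$ be the image of this direction under $D\Phi_{k_i}(0)$. The matrix
$A$ turns the direction $\pi/2$ by the angle $\beta$, and it contracts angles in
the quadrant. Hence
\[
\beta\leq\vartheta_i-\vartheta_{i-1}\leq\beta+\varepsilon .
\]
By \eqref{eq:numbers}, each interval of length $0.2$ contains one of
$\vartheta_1,\dots,\vartheta_{52}$ modulo $2\pi$. For $1\leq i\leq52$, the map
$\Phi_{k_i}\circ\dots\circ\Phi_{k_1}$ takes a short initial segment of the
positive $\eta$-axis, by admissible steps, onto a curve
$\Gamma_i=\{\theta=\vartheta_i+O(\rho)\}$ issuing from the origin. By the
intermediate value theorem, $\gamma_l$ meets some $\Gamma_i$ once $l$ is large.

This gives a chain of $n=i+l$ steps. Its first $i$ steps add $O(8^{-l})$ to the
sum, and \eqref{eq:converge} follows. At $w_0$ the vector $\partial_\eta$ has
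infinite slope and $\partial_y$ has slope $0$. The last assertion therefore
follows from Lemma \ref{lem:adm}(c) and (d).
\end{proof}

\section{Construction of regular rays}\label{sec:rays}

We now prove Lemma \ref{lem:rays}. Fix $z_*=(x_*,y_*)$ with $0<x_*\leq\pi$ and
$y_*>0$ small. By \eqref{eq:line}, the lines through $z_*$ are those whose data
lie on the curve
\[
\gamma_*=\{\ell(w)=y_*\},\qquad\ell(w)=y+x_*\eta(1-\eta^2)^{-1/2}.
\]
On this curve we put
\begin{equation}\label{eq:u}
u=\tfrac12y\eta+x_*(1-\eta^2)^{-1/2}=x_*+\tfrac12y_*\eta+O(\eta^4).
\end{equation}
The differential of $x_*(1-\eta^2)^{-1/2}$ along $\gamma_*$ is $-\eta\,dy$, so
$du=\alpha$.

Consider a chain with $w_n\in\gamma_*$ and $|w_n|<\kappa x_*$. By Lemma
\ref{lem:adm}(a), the corners of its successive loops have strictly increasing
$x$-coordinates in $(0,x_*)$. So the chain defines an open ray from $0$ to
$z_*$, with modes
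\[
0,\ k_1',\ k_1'',\ 0,\ \dots,\ 0,\ k_n',\ k_n'',\ 0 .
\]
Since $y\eta=0$ at $w_0$, its duration is
\begin{equation}\label{eq:duration}
\sum_{i=1}^n\mathcal A_{k_i}(w_{i-1})+x_*(1-\eta_n^2)^{-1/2}
=u(w_n)+\sum_{i=1}^n\sigma_{k_i}(w_{i-1}).
\end{equation}
Arcs of mode $0$ have no conjugate points. Neither do the other arcs of the ray
if $\rho_0$ is small, because they are short and the fibers of $\Sigma_j$ are
ellipses. Thus property (1) of Definition \ref{def:reg} holds.

We need one observation for property (3). At the base point of a corner with
modes $i,j$ we have $V_i\neq V_j$, by \eqref{eq:distinct}. Hence $C_{ij}$ has
exactly two covectors over this point: the corner itself and a negative multiple
of it. For small $\rho_0$ they lie in $\mathcal U_+$ and $\mathcal U_-$, and we
call them \emph{positive} and \emph{negative}. By Lemma \ref{lem:drift}, an arc
of duration at most $3\pi$ between two such covectors preserves the sign. Along
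it, $x$ increases or decreases according to this sign.

\subsection{Open rays}

Let $(t_*,z_*)\in\Omega$ with $c$ small, and consider the part of $\gamma_*$
where $|\eta|\leq y_*/2$. After scaling by $1/y_*$, it is $C^1$-close to the
segment $\{(1-x_*\eta,\eta):|\eta|\leq1/2\}$. This segment has slope
$|(1+x_*^2)\eta-x_*|\leq2$, and $d\theta/d\eta\geq0.4$ along it. So each point
of $\gamma_*$ with $|\eta|\leq y_*/4$ is the center of a target contained in
this part. By \eqref{eq:u}, one of these targets has value $t_*$. Also
$|w|<2y_*<\kappa x_*$ on it.

Proposition \ref{prop:chains} and \eqref{eq:duration} now give open rays whose
durations tend to $t_*$. The image of $\partial_\eta$ has slope $\geq7$, so it
is not tangent to $\gamma_*$. This is property (2).

Consider any open ray with the same duration, endpoint and labels as one of
these. Its duration is less than $2$, so it stays in a disc about $0$ that
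embeds in $X$. Its first arc is a straight segment to a point with $x>0$. Hence
its first corner is positive, and so are all the others. Thus $x$ increases
along it and the labels occur in the original order. Its corners, and therefore
its arcs, are those of the original ray. This proves property (3), and with it
Lemma \ref{lem:rays}(i).

\subsection{Closed rays}

Take $z_*=(\pi,\delta)$ with $\delta>0$ small. We use the part of $\gamma_*$
where $|\theta-\arctan\pi|\leq0.1$. After scaling by $1/\delta$, it is
$C^1$-close to a segment of the line $y+\pi\eta=1$, centered at the point
nearest to the origin. On this part we have
\begin{equation}\label{eq:foot}
y>0,\qquad|w|<\frac{1.1\,\delta}{\sqrt{1+\pi^2}},
\end{equation}
and both $\ker d\ell$ and $\ker d\eta$ have slope less than $1$. The function
$u=\pi+O(\delta^2)$ is strictly monotone there. So the values of the targets in
this part fill an interval, whose interior we denote by $\frac12J$. By
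Proposition \ref{prop:chains}, each point of $\frac12J$ is a limit of durations
of open rays from $0$ to $z_*$.

The map $\iota(z,\zeta)=(-z,\zeta)$ is anti-symplectic, and
$p_j\circ\iota=p_{\bar\jmath}$, where $\bar0=0$. It therefore takes rays to time
reversed rays. It fixes the fibers of $T^*X$ over $0$ and $z_*$ pointwise. Each
of our open rays, followed by its reversed mirror image, is thus a closed ray of
twice the duration. Call this duration $T$; then $T<3\pi$. We start the closed
ray at its first corner with $x>0$, whose base point we call $z_1$. Property (1)
holds for it and for its iterates.

Let $M=\left(\begin{smallmatrix}m_{11}&m_{12}\\m_{21}&m_{22}\end{smallmatrix}
\right)\in SL_2(\R)$ be the linearized holonomy from $\{x=0\}$ to $\{x=\pi\}$,
in the coordinates $(y,\eta)$. Put $R=\operatorname{diag}(-1,1)$. The linearized
holonomy of the closed ray is conjugate to $RM^{-1}RM$, which has trace
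$2+4m_{12}m_{21}$. Here $m_{12}$ is the value of $d\ell$ on the image of
$\partial_\eta$ at $w_n$, and $m_{21}$ is the value of $d\eta$ on the image of
$\partial_y$. By the last part of Proposition \ref{prop:chains}, both tend to
infinity in absolute value. For large $n$ the holonomy is therefore hyperbolic,
and property (2) holds for every iterate.

Property (3) will follow from the next lemma.

\begin{lem}\label{lem:rigid}
Let $\delta$ be small, and fix one of the closed rays just constructed. Consider
any ray all of whose labels occur in the fixed one. Then each piece of it that
has duration at most $3\pi$, and runs from a corner over $z_1$ to a corner over
$z_1$, coincides with the fixed ray.
\end{lem}

\begin{proof}
All corners of the fixed ray are within $O(\delta)$ of $m_+$. The corners of the
piece have a common sign, so $x$ is strictly monotone along it, with speed less
than $1.1$. The total change of $x$ is thus $\pm2\pi$. Exactly one arc is
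\emph{long}, in the sense that it lifts to an arc between points within
$O(\delta)$ of $0$ and of $\pm(2\pi,2\delta)$. The other arcs have duration
$O(\delta)$. By the last part of Lemma \ref{lem:drift}, the long arc has mode
$0$.

Write $\bar w=(-y,\eta)$. Near the origin, the lines of the fixed ray have the
data
\[
\bar w_n,\ \dots,\ \bar w_1,\ \bar w_0=w_0,\ w_1,\ \dots,\ w_n,
\]
in the order of increasing $x$. The long arc, whichever way it runs, lies on a
line passing near $0$ and $(2\pi,2\delta)$. Its data $w^-$ and $w^+$ relative to
these two lattice points belong to the list above. By \eqref{eq:line} they
satisfy
\[
\ell(w^-)+\ell(\overline{w^+})=2\delta .
\]
Now $\ell(w_n)=\delta$. At every other point of the list $\ell<\delta$, by
\eqref{eq:foot} and the inequality $|w_i|<|w_n|/2$ for $i<n$. Hence $w^-=w_n$
and $w^+=\bar w_n$. Only one corner has a line with datum $w_n$, and mode $0$ is
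outgoing there. Only one has a line with datum $\bar w_n$, and mode $0$ is
incoming there. So the long arc is that of the fixed ray, and all corners of the
piece are positive.

Each short arc now starts like an arc of the fixed ray. Suppose its mode is not
$0$. Then this mode determines the next one, and near $m_+$ the trajectory meets
the corresponding surface $C_{ij}$ only once. So the arc ends at the next corner
of the fixed ray. Suppose its mode is $0$. Then it ends at a corner whose
incoming line has the same datum. The norms $|w_i|$ increase strictly, so this
is the next corner, unless $\bar w_i=w_i$ for some $i\geq1$ and the arc jumps
from the mirrored half to a corner beyond $z_1$. Such a jump would make the
total change of $x$ exceed $2\pi$.
\end{proof}

Finally, consider a closed ray with the duration, the labels and the initial
label of the $q$-fold iterate. It splits into $q$ pieces from $z_1$ to $z_1$. By
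Lemma \ref{lem:rigid}, each piece either is the fixed ray or has duration
greater than $3\pi>T$. The total duration is $qT$, so every piece is the fixed
ray. This proves property (3) and completes the proof of Lemma \ref{lem:rays}.

\section{Absence of cancellation}\label{sec:cancel}

We turn to Lemma \ref{lem:cancel}. Fix a regular ray of duration $T$, and let
$\chi\in C_c^\infty(0,\infty)$ equal $1$ near $T$. For $\lambda\geq1$ and any
smooth matrix function $B$, Hermitian or not, put
\[
K_\lambda(B)=\int\chi(t)e^{i\lambda t}e^{-itP_B}\,dt .
\]
Suppose that $\|B\|_{C^1}\leq R$, and let $Q=P_B+i(R+1)$. Integration by parts
in $t$ gives $\|Q^2K_\lambda(B)Q^2\|_{L^2\to L^2}\leq C_R\lambda^4$. By
ellipticity, $K_\lambda(B)$ maps $H^{-2}$ to $H^2$ with norm
$O_R(\lambda^4)$. In particular it is of trace class and has a continuous
kernel.

If the ray is open, let $F_\lambda(B)$ be the value of this kernel at $(z_*,0)$,
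in the $2\times2$ block from mode $0$ to mode $0$. If the ray is closed, let
$F_\lambda(B)=\tr K_\lambda(B)$. In both cases
\begin{equation}\label{eq:poly}
|F_\lambda(B)|\leq C_R\lambda^4\qquad\text{for }\|B\|_{C^1}\leq R .
\end{equation}
The Dyson series shows that $K_\lambda(B)$ is an entire function of $B$ with
values in the bounded operators on $L^2$. It is locally bounded from $H^{-2}$ to
$H^2$, so $F_\lambda$ is entire too. Let $F_\lambda^{(N)}$ be its $N$th
derivative at $B=0$, a symmetric multilinear form. Cauchy's inequalities give
\begin{equation}\label{eq:multi}
|F_\lambda^{(N)}(B_1,\dots,B_N)|\leq C\lambda^4\prod_i\|B_i\|_{C^1}.
\end{equation}

Let the corners of the ray lie over $z_1,\dots,z_N$, with repetitions allowed.
Let $\mathsf E_i$ be the matrix unit that sends the incoming mode of the $i$th
corner to its outgoing mode. Choose $\psi_i\in C^\infty(X)$ equal to $1$ near
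$z_i$.

\begin{prop}\label{prop:phase}
Suppose that $\chi$ and the $\psi_i$ are supported close enough to $T$ and to
the $z_i$. Then there are $c_1\neq0$, $\mu\in\R$ and $l\in\mathbb N$ such that,
for all $b_i\in C^\infty(X)$ with $b_i(z_i)=1$,
\[
\big|F_\lambda^{(N)}(\psi_1b_1\mathsf E_1,\dots,\psi_Nb_N\mathsf E_N)
-c_1\lambda^\mu e^{i\lambda T}\big|
\leq C\lambda^{\mu-1}\prod_i\|b_i\|_{C^l}.
\]
\end{prop}

\begin{proof}
Put $B_i=\psi_ib_i\mathsf E_i$ and $U(s)=\bigoplus_je^{-isP_j}$. The $N$th
derivative of $K_\lambda$ at $0$ is the sum, over all orderings of the $B_i$, of
\begin{equation}\label{eq:dyson}
(-i)^N\int_{\R_+^{N+1}}\chi(|s|)e^{i\lambda|s|}\,
U(s_N)B_NU(s_{N-1})\cdots B_1U(s_0)\,ds,
\end{equation}
where $|s|=s_0+\dots+s_N$. For the trace we first differentiate once. The
derivative of $\tr K_\lambda(B)$ in the direction $B_1$ is
$-i\tr(B_1\tilde K_\lambda(B))$, where $\tilde K_\lambda$ is defined with
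$t\chi(t)$ in place of $\chi(t)$. We then apply \eqref{eq:dyson} to
$\tilde K_\lambda$ and $B_2,\dots,B_N$.

In either case an ordering contributes only if consecutive modes match. Its
contribution is the integral of a product of kernels $e_j$, over the durations
$s_i$ and over $N$ points in the supports of the $\psi_i$. By Definition
\ref{def:reg}(1), each kernel is evaluated away from the diagonal. By finite
propagation speed, the $s_i$ are then bounded below by a positive constant on
the support of the integrand. So no boundary terms arise.

Insert the representations (F1). We integrate by parts in the $s_i$. Up to
$O(\lambda^{-\infty})$, this removes the smooth remainders, the negative
eigenvalues, and the regions where some $|\omega_i|$ is not comparable to
$\lambda$. After the substitution $\omega_i\mapsto\lambda\omega_i$, we are left
with integrals over compact sets with the phase $\lambda(|s|+\sum\varphi_i)$.

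Stationarity in $\omega_i$ and $s_i$ says that consecutive points are joined by
an arc of the prescribed mode and of duration $s_i$. Stationarity in the points
says that the covectors match. The stationary points therefore correspond to
rays. As the supports of $\chi$ and the $\psi_i$ shrink, such rays can only
accumulate at rays of duration $T$ with the given labels. By Definition
\ref{def:reg}(3), for small supports they all lie close to the given ray. In
particular they occur only for the orderings that reproduce its sequence of
labels.

Near the given ray we use (F2). Stationary phase in the pairs $(s_i,\omega_i)$
gives a factor $\lambda^{1/2}$ for each arc, and leaves an integral over the $N$
points with phase $\lambda\mathcal T$. By Lemma \ref{lem:hess}, this phase has
just one critical point nearby, which is non-degenerate and has critical value
$T$. The leading coefficient is a non-zero multiple of the product of the
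matrices $\nu(\zeta')\nu(\zeta)^*$ along the ray, or of the trace of this
product. It does not vanish, since the covectors match at the corners and $\nu$
does not depend on the mode. All orderings that reproduce the labels give the
same leading coefficient. We obtain $\mu=(1-N)/2$ for an open ray and $\mu=-N/2$
for a closed one. The errors are bounded by finitely many derivatives of the
amplitudes \cite[Theorems 7.7.1 and 7.7.5]{Ho}, and the amplitudes are
multilinear in the $b_i$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cancel}]
Choose a sequence of cutoffs $\chi$ as in Proposition \ref{prop:phase}, with
supports shrinking to $T$. If $B\in\B$ does not have the asserted singularity,
then $F_\lambda(B)=O(\lambda^{-\infty})$ for one of these cutoffs. It thus
suffices to fix $\chi$ and to show that this decay holds only on a meagre set.

Suppose that it holds on a non-meagre set. By \eqref{eq:poly} and Proposition
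\ref{prop:entire}, for every $m$,
\begin{equation}\label{eq:rapid}
|F_\lambda^{(N)}(B_1,\dots,B_N)|\leq C_m\lambda^{-m}\prod_i\|B_i\|_\B,
\qquad B_i\in\B\otimes\C .
\end{equation}
Let $q_i\geq0$ be a trigonometric polynomial on $X$ that vanishes only at $z_i$.
For a large constant $L$ put $b_i=\lambda^{-Lq_i}$. Then $b_i(z_i)=1$, and as
$\lambda\to\infty$,
\begin{gather*}
\|b_i\mathsf E_i\|_\B=O(\lambda^{CL}),\qquad\|b_i\|_{C^l}=O(\log^l\lambda),\\
\|(1-\psi_i)b_i\|_{C^1}=O(\lambda^{-c_2L}),
\end{gather*}
where $C,c_2>0$ do not depend on $L$. By \eqref{eq:rapid},
$F_\lambda^{(N)}(b_1\mathsf E_1,\dots,b_N\mathsf E_N)=O(\lambda^{-\infty})$.
Inserting the cutoffs and using \eqref{eq:multi}, we find
\[
F_\lambda^{(N)}(\psi_1b_1\mathsf E_1,\dots,\psi_Nb_N\mathsf E_N)
=O(\lambda^{5-c_2L}).
\]
By Proposition \ref{prop:phase}, the left side equals
$\lambda^\mu e^{i\lambda T}(c_1+o(1))$. This is a contradiction once
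$5-c_2L<\mu$.
\end{proof}

\section{Singularities of the trace and of the fundamental solution}
\label{sec:end}

Theorem \ref{thm:main} is now proved. A residual subset of $\B$ is dense, so
Theorem \ref{thm:trace} follows, with $B$ as small as we please.

\begin{proof}[Proof of Theorem \ref{thm:huygens}]
Let $n=2$, and lift an operator $P_B$ from Theorem \ref{thm:main} to $\R^2$. For
$|t|<1$ its fundamental solution $E$ is supported in a disc that embeds in $X$,
and there it agrees with $E_B$. Suppose that $E(t_0)$ is smooth near a point
$z_0$. Then $E(t_0)$ is the sum of a test function and a distribution that
vanishes near $z_0$. By finite propagation speed, $E$ is smooth near
$(t_0,z_0)$. Hence, for $0<t_0<1$, the set $\sing E(t_0)$ contains the slice
$\Omega_{t_0}=\{z:(t_0,z)\in\Omega\}$. This slice is open and non-empty.

For $n>2$, let $Q$ be the constant coefficient Dirac operator of mass one on
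$\R^{n-2}$, and take $P=P_B\otimes1+1\otimes Q$. Its fundamental solution is
$E(t)\otimes e^{-itQ}\delta_0$. In the open ball of radius $t$ the second factor
is given by Bessel functions. It is smooth and non-zero on a non-empty open
subset $W_t$ of this ball. The singular support of the product therefore
contains $\Omega_t\times W_t$.
\end{proof}

\appendix

\section{An estimate for entire functions}\label{sec:app}

Here we prove the statement used in \eqref{eq:rapid}. It is essential that the
exponent $d$ below does not depend on $R$.

\begin{prop}\label{prop:entire}
Let $\B$ be a real Banach space. Let $F_\lambda$, $\lambda\geq1$, be entire
functions on $\B\otimes\C$, with values in a finite dimensional space, such that
$|F_\lambda(B)|\leq C_R\lambda^d$ for $\|B\|\leq R$ and all $R$. Suppose that
$F_\lambda(B)=O(\lambda^{-\infty})$ for all $B$ in a non-meagre subset of $\B$.
Then, for each $N$, the $N$th derivative of $F_\lambda$ at $0$ has norm
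$O(\lambda^{-\infty})$.
\end{prop}

\begin{proof}
Fix $r>0$. As $R\to\infty$, the harmonic measure of $[-r,r]$ in
$\{|\tau|<R\}\setminus[-r,r]$ tends to $1$, uniformly on the unit disc. By the
two constants theorem there is thus $R=R(r)$ such that every entire function $G$
on $\C$ satisfies
\begin{equation}\label{eq:two}
\max_{|\tau|\leq1}|G|\leq
\Big(\max_{[-r,r]}|G|\Big)^{1/2}\Big(\max_{|\tau|\leq R}|G|\Big)^{1/2}.
\end{equation}
Fix $m$. For $C\in\mathbb N$, the sets
\[
\{B\in\B:|F_\lambda(B)|\leq C\lambda^{-m}\text{ for all }\lambda\geq1\}
\]
are closed, and their union is not meagre. So one of them contains a ball, with
center $B_0$ say. Let $B\in\B$ with $\|B\|\leq1$. Applying \eqref{eq:two} to
$G(\tau)=F_\lambda(B_0+\tau(B-B_0))$ gives
$|F_\lambda(B)|\leq C\lambda^{(d-m)/2}$, uniformly in $B$. Applying it again to
$G(\tau)=F_\lambda(\tau B)$ gives
\[
|F_\lambda(\tau B)|\leq C\lambda^{(3d-m)/4},\qquad\tau\in\C,\ |\tau|\leq1 .
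\]
By Cauchy's inequalities, polarization and complex multilinearity, the $N$th
derivative at $0$ has norm $O(\lambda^{(3d-m)/4})$. Since $m$ is arbitrary, the
proposition follows.
\end{proof}

\end{document}
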